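\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\NN{\mathbb{N}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cO{\mathcal{O}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newcommand\fX{\mathfrak{X}}
\newcommand\fm{\mathfrak{m}}
\newcommand\bH{\mathbf{H}}
\newcommand\bS{\mathbf{S}}
\newcommand\one{\mathbf{1}}
\newcommand\rH{\mathrm{H}}
\newcommand\ri{\mathrm{i}}
\newcommand\Jun{\mathrm{Jun}}
\newcommand\bmu{\boldsymbol{\mu}}
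\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}

\title[The quantum connection of orbifold del Pezzo surfaces]{On the quantum connection of orbifold del Pezzo surfaces with a toric degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming two conjectures in orbifold Gromov--Witten theory, Oneto and Petracci matched a specialisation of the quantum period with the classical period of a maximally mutable Laurent polynomial, for 25 families of del~Pezzo surfaces with $\frac13(1,1)$ points. The quantum period is one component of the J-function, restricted to the anticanonical line.

We prove a mirror theorem for the whole quantum connection. It is unconditional, and it holds for the generic $\QQ$-Gorenstein deformation of every toric del~Pezzo surface. We compute all components of the J-function with all Novikov variables. We identify the quantum connection, with its pairing, with the Brieskorn module of the mirror over the entire parameter space. Finally we show that the $\widehat\Gamma$-integral structure is exactly the lattice of integration cycles.
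\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $P$ be a Fano polygon and let $X$ be a generic $\QQ$-Gorenstein deformation of the toric surface $X_P$. Conjecture~B of Akhtar et al.\ \cite{ACC} predicts that the regularised quantum period of $X$ is the classical period of the maximally mutable Laurent polynomials supported on $P$. Oneto and Petracci \cite[Theorem~2.2]{OP} obtained this equality for 25 of the 26 families with $\frac13(1,1)$ points, along an affine subspace of the parameters which is often a single point. They assumed orbifold versions of Quantum Lefschetz and of the Abelian/non-Abelian Correspondence.

Forms of these two hypotheses have since been proved by Wang \cite{Wan} and Webb \cite{Web}. With them, Sultani and Webb \cite{SW} found the full quantum period of $X_{1,7/3}$, and Gomez Saltachin \cite{GS1} proved Conjecture~B for $X_{1,1/3}$. For smooth Fano varieties there are general period theorems: see \cite{Joh} and the work of Mandel and Tonkonog cited there. For smooth del~Pezzo surfaces the $\widehat\Gamma$-class is studied in \cite{FWZ,HKLS}.

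An equality of periods is expected to come from a stronger statement. The quantum connection of $X$ should be the Gauss--Manin connection of the mirror, compatibly with pairings and integral structures. For toric orbifolds this is due to Iritani \cite{Iri} and Coates--Corti--Iritani--Tseng \cite{CCIT1,CCIT2}. In this paper we prove it for every Fano polygon, with no restriction on the singularities (Theorem~\ref{thm:main}). Taking one component of the J-function on the anticanonical line gives back the theorem of Oneto and Petracci, now unconditionally, for all 26 families and on the whole parameter space (Corollary~\ref{cor:B}). We do not treat surfaces without a toric degeneration, and our result on cycles concerns K-theory rather than derived categories.

We use no model of $X$ as a complete intersection. A crepant partial resolution of $X_P$ deforms to $X$ in a family whose total space is a smooth orbifold with an action of a two-dimensional torus, and we localise there. The idea of localising on the smooth total space of a degeneration is Gu\'er\'e's \cite{Gue}. The recursion that we solve is that of Givental \cite{Giv}, Brown \cite{Bro} and \cite{CCIT1}. The new point is that mutability of the Laurent polynomial cancels the poles which this recursion forbids.

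\subsection*{Highlights}
\begin{itemize}
\item In \S\ref{sec:mellin} we write an I-function directly in terms of the Laurent polynomial.
\item In \S\ref{sec:example} we compute the mirror map of $X_{1,1/3}$ by hand and compare it with \cite{OP,GS1}.
\item In \S\ref{sec:points} we construct the cycles mirror to sheaves supported at orbifold points.
\end{itemize}

\subsection*{Plan of the paper}
Section~\ref{sec:background} sets up both sides and states the main theorem. Section~\ref{sec:LG} studies the Landau--Ginzburg model, and Section~\ref{sec:smoothing} the equivariant smoothing. The three parts of the theorem are proved in Sections~\ref{sec:J}, \ref{sec:D} and~\ref{sec:gamma}. Section~\ref{sec:consequences} draws consequences for quantum periods and quantum cohomology.

\subsection*{Conventions}
The ground field is $\CC$, and qG stands for $\QQ$-Gorenstein. Cohomological degrees are complex degrees. We change the sign of $z$ in Givental cones, so that $J(z)$ lies on them. We fix a lattice $N\cong\ZZ^2$ with dual $M$, and put $T=N\otimes\CC^*$ and $T^\vee=\Spec\CC[N]$. The monomials on $T^\vee$ are $x^k$, and $\Omega=d\log x_1\wedge d\log x_2$. For $m\in M_\QQ$ we set $\partial_mx^k=m(k)x^k$.

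\section{Background}\label{sec:background}

\subsection{Polygons and parameters}\label{sec:notation}
Throughout the paper we are in the following situation.
\begin{itemize}
\item[($\star$)] $P\subset N_\RR$ is a convex lattice polygon with primitive vertices and with $0$ in its interior. The surface $X$ is a generic qG-deformation of the toric surface $X_P$ of its face fan. The orbifold $\cX$ has coarse space $X$ and isolated stacky points.
\end{itemize}

Orient the boundary of $P$ anticlockwise. An edge $E$ has a primitive direction $\eta_E$, and a primitive $h_E\in M$ takes a constant value $r_E>0$ on it. We call $h_E(k)$ the \emph{height} of $k$ and put $\nu(k)=\max_Eh_E(k)/r_E$. Cut $E$ into as many segments of lattice length $r_E$ as possible, followed by at most one shorter segment. The cones over these segments are called \emph{T-cones} and \emph{R-cones} respectively. They form a fan with primitive generators $\rho_1,\dots,\rho_n\in\partial P$. Let $X_0$ be its toric surface and $D_1,\dots,D_n$ the toric divisors.

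For a maximal cone $\sigma$ we write $\rho,\rho'$ for its generators in order, $u,u'\in M_\QQ$ for the dual basis, and $r,h,\eta$ for the data of its edge. Thus $h=r(u+u')$.

The singular points of $X$ correspond to the R-cones \cite{ACC}, with isotropy groups $G_\sigma=N/(\ZZ\rho+\ZZ\rho')$. The twisted sectors at such a point are indexed by the $b\in N$ with $0<u(b),u'(b)<1$, and $\one_b$ has degree $\nu(b)$. Let $\Jun$ be the set of all these $b$ with $\nu(b)<1$. In \S\ref{sec:family} we identify $\rH^\bullet(X;\QQ)$ with $\rH^\bullet(X_0;\QQ)$. So the Chen--Ruan cohomology $\bH=\rH^\bullet_{\mathrm{CR}}(\cX;\CC)$ has dimension
\[
\mu=\#\{\text{T-cones}\}+\sum_{\text{R-cones}}|G_\sigma|.
\]

Fix a sufficiently divisible integer $e$. The parameter space is
\[
\cB=\Spec\CC[q_1^{\pm1/e},\dots,q_n^{\pm1/e}][a_b:b\in\Jun],
\]
graded by $\deg q_i=1$ and $\deg a_b=1-\nu(b)$. We also put $\deg z=1$ and $\deg x^k=0$. Embed $\rH_2(X_0;\QQ)$ in $\QQ^n$ by $d\mapsto(D_i\cdot d)_i$, so that $q^d$ is the Novikov variable.

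Let $\varphi\colon N_\RR\to\RR^n$ be the piecewise linear map sending $\rho_i$ to the $i$th basis vector, and let $\varphi_\sigma$ be the linear map equal to $\varphi$ on $\sigma$. Put
\[
w^k=q^{\varphi(k)}x^k,\qquad x_\sigma^k=q^{\varphi_\sigma(k)}x^k,\qquad y_\sigma=x_\sigma^\eta .
\]
If $\sigma,\sigma'$ share the ray $\rho_i$, and $\ell\in M$ is primitive, zero on $\rho_i$ and non-negative on $\sigma$, then
\begin{equation}\label{eq:wall}
\varphi_\sigma-\varphi_{\sigma'}=\ell\cdot[D_i].
\end{equation}
By convexity of nef support functions, $\varphi(k)-\varphi_\sigma(k)$ lies in the Mori cone of $X_0$, and it vanishes only for $k\in\sigma$. Let $\Lambda$ be the ring of power series in the $a_b$ and in the $q^d$ with $d\in\frac1e\ZZ^n$ in the Mori cone. Let $\fm$ be its maximal ideal.

\subsection{The quantum connection}\label{sec:QDM}
We follow \cite[\S2]{Iri}. Let $\tau=\sum_{b\in\Jun}\tau_b\one_b$, with $\tau_b\in\cO(\cB)$ of degree $1-\nu(b)$, and put $\mathbf t=\sum D_i\log q_i+\tau$. Since $X$ is del~Pezzo, the dimension axiom makes the quantum product $\star_{\mathbf t}$ polynomial on $\cB$. The \emph{quantum connection} is the graded module
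\[
\cQ_\tau=\bH\otimes\cO(\cB)[z],\qquad z\nabla_\xi=z\xi+(\xi\mathbf t)\star_{\mathbf t},
\]
where $\xi$ is a vector field on $\cB$. The connection in the direction of $z$ is determined by the grading. The orbifold Poincar\'e pairing between the fibres at $z$ and $-z$ is flat and has degree $-2$.

Descendant invariants give a fundamental solution $\bS=q^{D/z}S$, where $q^{D/z}=\prod q_i^{D_i/z}$. It satisfies $\bS\circ z\nabla_\xi=z\xi\circ\bS$, and $z\bS(\one)$ is the J-function $J_\cX(\mathbf t,z)$. The difference $S-\mathrm{Id}$ is a series in $z^{-1}$ whose coefficients are functions of positive degree on $\cB$. It converges for $z\ne0$.

The \emph{central charge} of $V\in K(\cX)$ is the multivalued function on $\cB$
\begin{equation}\label{eq:charge}
Z_V=\int_{\mathrm I\cX}\bS(\one)|_{z=-1}\cup\mathrm{inv}^\star\widehat\Gamma\cup(2\pi\ri)^{\deg_0}\,\widetilde{\mathrm{ch}}(V).
\end{equation}
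Here $\deg_0$ is the degree without the age shift. The class $\mathrm{inv}^\star\widehat\Gamma$ equals $\Gamma(u(b))\Gamma(u'(b))$ on the sector $b$. On the untwisted sector it equals $\exp\big(\Gamma'(1)c_1+\zeta(2)(\frac12c_1^2-c_2)\big)$. Transporting one of two solutions along a half turn in $z$, and using the Poincar\'e pairing, gives a bilinear form on solutions. On the $Z_V$ it is a non-zero constant multiple of the Euler form \cite[Proposition~2.10]{Iri}.

\subsection{Mirror Symmetry for orbifold del~Pezzo surfaces}\label{sec:mirror}
Let $\mathbf L^{\mathrm T}(P)$ be the affine space of maximally mutable Laurent polynomials on $P$ with T-binomial edge coefficients and zero constant term \cite{ACC}. Let $\pi_f(t)=\sum_j\mathrm{coeff}_1(f^j)t^j$, and let $\widehat G_X$ be the regularised quantum period \cite[\S2.1]{OP}.

\begin{conjecture}[Conjecture B of \cite{ACC}]\label{conj:B}
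For some affine-linear isomorphism $\Phi\colon\mathbf L^{\mathrm T}(P)\to\bigoplus_{b\in\Jun}\CC\one_b$ one has $\widehat G_X(\Phi(f);t)=\pi_f(t)$ for all $f$.
\end{conjecture}

We now put Novikov variables into these polynomials. Set
\[
W_\sigma=\begin{cases}w^\rho(1+y_\sigma)^r&\text{for a T-cone,}\\ w^\rho+w^{\rho'}&\text{for an R-cone.}\end{cases}
\]
For an edge $E$ with first vertex $\rho_E$, let $W_E$ be the product of $w^{\rho_E}$ and of the ratios $W_\sigma/w^\rho$ for all cones $\sigma$ over $E$. Let $F_E=\prod(1+y_\sigma)$, the product being over the T-cones over $E$. Call a Laurent polynomial \emph{mutable} if, for all $E$ and $j>0$, its part of height $j$ is divisible by $F_E^j$. By Lemma~\ref{lem:W} there is a unique mutable $W\in\cO(\cB)[N]$ supported on $P$ which has edge parts $W_E$, constant term $0$, and coefficient $a_b$ at $w^b$ for each $b\in\Jun$.

The domain of $W$ is a surface of the kind considered in \cite{GHK,Lut}. Take a smooth toric compactification of $T^\vee$ which has, for each $E$, a divisor where $x^k$ has a pole of order $h_E(k)$. For each T-cone $\sigma$ over $E$ in turn, blow up the point $y_\sigma=-1$ on the strict transform of that divisor. This gives a smooth projective family $\overline Y\to\cB$. Let $B$ be the strict transform of the toric boundary and let $Y=\overline Y\smallsetminus B$. The form $\Omega$ is nowhere zero on $Y$, and $W$ is regular on $Y$ (\S\ref{sec:brieskorn}). The \emph{Brieskorn module} is
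\[
\cG=\mathbb H^2\big(Y,(\Omega^\bullet_{Y/\cB}[z],\,zd+dW)\big),
\]
with its Gauss--Manin connection and its duality pairing.

\begin{theorem}\label{thm:main}
Let $P,X,\cX$ be as in $(\star)$. There are functions $\tau_b\in\cO(\cB)$ of degree $1-\nu(b)$ such that $(q,a)\mapsto(q,\tau)$ is an automorphism of $\cB$ and the following hold.
\begin{enumerate}
\item[(i)] $J_\cX(\mathbf t,z)$ is the series $I$ constructed from $W$ in \eqref{eq:I}.
\item[(ii)] There is an isomorphism $\cQ_\tau\to\cG$ of graded $\cO(\cB)[z]$-modules sending $\one$ to $[\Omega]$. It identifies the connections, and it identifies the pairings up to a non-zero constant.
\item[(iii)] The integrals $\int_\gamma e^{-W}\Omega$, where $\gamma$ runs over the rapid decay $2$-cycles of $(Y,W)$ with integer coefficients, are exactly the central charges $Z_V$ with $V\in K(\cX)$.
\end{enumerate}
\end{theorem}

\section{The Landau--Ginzburg model}\label{sec:LG}

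\subsection{The superpotential}
Let $\sigma$ lie over $E$. By \eqref{eq:wall}, we have $y_{\sigma'}\in\fm\,y_\sigma$ for the later cones $\sigma'$ over $E$, and $y_{\sigma'}^{-1}\in\fm\,y_\sigma^{-1}$ for the earlier ones. Hence
\begin{equation}\label{eq:edge}
W_E=W_\sigma F_\sigma^{\,r},
\end{equation}
where $F_\sigma\equiv1\pmod\fm$ is an $\fm$-adically convergent series in $y_\sigma^{\pm1}$. The series $\log F_\sigma$ is a combination of terms $\log(1+cy_\sigma^j)$ with $j\neq0$, so it has no constant term. If $\sigma$ is an R-cone, then $F_\sigma=\prod(1+y_{\sigma'}^{-1})$ is $F_E$ times a monomial.

\begin{lemma}\label{lem:W}
The polynomial $W=\sum c_kw^k$ of \S\ref{sec:mirror} exists and is unique. It is homogeneous of degree $1$ and affine-linear in $a$. Moreover:
\begin{enumerate}
\item[(a)] $c_k\in\Lambda$, and if $k\notin\Jun$ is interior to $P$ then $c_k$ lies in the ideal generated by the $q^d$ with $d\ne0$. In particular $W-W_\sigma$ has coefficients in $\fm$ when written in the monomials $x_\sigma^k$.
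\item[(b)] $\partial W/\partial a_b$ is the sum of $w^b$, of terms of the same height in the T-cones over the edge of $b$, and of terms with $\nu(k)<\nu(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The unknown coefficients sit in the interiors of T-cones, at heights $0<j<r$. A T-cone has exactly $j$ lattice points at such a height. So if $E$ carries $m$ T-cones, the unknowns at height $j$ belong to $mj$ consecutive monomials. These form a basis modulo $F_E^j$, because the extreme coefficients of $F_E$ are units. Every other lattice point of $P$ at this height lies in $\Jun$ or has $\nu(k)>j/r$. Decreasing induction on $\nu$ gives existence and uniqueness, and also homogeneity, affine-linearity and (b).

For boundary points, (a) follows from \eqref{eq:edge}. For the others we use the same induction. For each T-cone $\sigma$ over $E$, write the condition that $(1+y_\sigma)^j$ divides the part of height $j$, using the monomials $x_\sigma^k$. This is a system of $mj$ linear equations over $\Lambda$ in the $mj$ unknowns. A point outside $\sigma$ enters the equations of $\sigma$ with a factor $q^d$, $d\ne0$. Modulo these factors the system is therefore homogeneous, with an invertible block diagonal matrix. This proves (a).
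\end{proof}

\subsection{The Brieskorn module}\label{sec:brieskorn}
Fix an edge $E$ and $k_1\in N$ of height $1$. Put $y=x^{\eta_E}$ and $p=F_Ex^{k_1}$. The functions $x^{-k_1}$, $p$, $y^{\pm1}$ are regular along the exceptional curves over $E$ in $Y$. By mutability $W$ is a polynomial in them, so $W$ is regular on $Y$.

Along the interior of the component of $B$ attached to $E$, the pair $(1/p,y)$ is a coordinate system, and $W=\sum_{j\le r}p^jg_j(y)$ with $g_j$ Laurent polynomials. The leading coefficient $g_r$ is a monomial or a binomial, so its roots in $\CC^*$ are simple. At all other points of $B$ a single vertex monomial of $W$ dominates. Hence the polar divisor $\Delta$ of $W$ has support $B$, and, for every value of the parameters,
\begin{equation}\label{eq:tame}
\text{the section $dW$ of $\Omega^1(\log B)(\Delta)$ has no zero on $B$.}
\end{equation}

\begin{proposition}\label{prop:G}
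The module $\cG$ is locally free of rank $\mu$ over $\cO(\cB)[z]$, and its formation commutes with base change. It has a flat non-degenerate pairing of degree $-2$ between the fibres at $z$ and $-z$, with values in $\cO(\cB)[z]$.
\end{proposition}

\begin{proof}
As in \cite{Yu}, for a divisor $A$ supported on $B$ consider the complex
\[
\cK(A)^i=\Omega^i_{\overline Y/\cB}(\log B)(A+i\Delta)[z]
\]
with differential $zd+dW$. If $B'$ is a component of $B$, then $\cK(A+B')/\cK(A)$ is a Koszul complex of $dW|_{B'}$, which is exact by \eqref{eq:tame}. So all the $\cK(A)$ are quasi-isomorphic to their union, the twisted de Rham complex of $Y$. Its hypercohomology is thus computed by a perfect complex which commutes with base change.

The product $\cK(0)^i\otimes\cK(-2\Delta-B)^{2-i}\to\Omega^2_{\overline Y/\cB}[z]$, with opposite signs of $dW$ on the two factors, defines the pairing. By Serre duality it pairs $\mathbb H^i$ and $\mathbb H^{4-i}$ perfectly on every fibre. For $z\ne0$ it is Poincar\'e duality for twisted de Rham cohomology, so it is flat. Giving $i$-forms the extra degree $2-i$ makes the differential homogeneous of degree $0$, and then the pairing has degree $-2$.

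On a fibre we have $K_{\overline Y}+B=0$. So the Euler characteristic of $\cK(0)$ is $c_2(\Omega^1(\log B)(\Delta))=\chi_{\mathrm{top}}(Y)+\Delta^2$. The first summand is the number of T-cones. The second is the normalised area of $P$, less $r^2$ for each T-cone. The total is $\mu$.

It remains to show that $\mathbb H^i=0$ on every fibre for $i\ne2$. Over $z\ne0$ the hypercohomology sheaves are coherent with an integrable connection, hence locally free. By semicontinuity we may therefore take $z=0$. Clearly $\mathbb H^0=0$, so by duality it suffices to treat $\mathbb H^1$.

Since $\rH^1(\cO_{\overline Y})=0$, a class in $\mathbb H^1$ is represented by a global section $\alpha$ of $\Omega^1(\log B)(\Delta)$ with $\alpha\wedge dW=0$. Write $\alpha=g\,dW$. By \eqref{eq:tame} the poles of $g$ are bounded by $\sum(m_C-1)C$, where $C$ runs over the complete curves in $Y$ and $m_C$ is the multiplicity of $C$ in its fibre of $W$. So $g$ is regular on the closure of a general fibre of $W$, and is therefore algebraic over $\CC(W)$.

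By L\"uroth's theorem, the algebraic closure of $\CC(W)$ in $\CC(N)$ is a field $\CC(\theta)$. Write $W=R(\theta)$ with $R(\infty)=\infty$. Then $\theta$ is a Laurent polynomial. If $R$ had a finite pole $c$, then $\theta-c$ would be a monomial and $P$ would be a segment. So $R$ is a polynomial, and its degree divides the vertices of $P$. These are primitive, so $g\in\CC(W)$. The bound on the poles allows neither $B$ nor a whole fibre. Hence $g$ is constant and $\alpha$ is exact.
\end{proof}

\section{An equivariant smoothing}\label{sec:smoothing}

\subsection{The family}\label{sec:family}
The fixed point of a T-cone is the singularity $\{\alpha\beta=\zeta^r\}/\bmu_r$. For $r\geq2$ its miniversal qG-deformation is $\alpha\beta=\zeta^r+s$, whose Milnor fibre is a rational homology ball. The singularities of R-cones are qG-rigid. See \cite{ACC,HP} for these facts.

\begin{proposition}\label{prop:family}
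There are a smooth affine $T$-variety $U$ with a single fixed point $0$, a smooth orbifold $\fX$, and a flat equivariant morphism $\fX\to U$, projective on coarse spaces, with the following properties. The central fibre has coarse space $X_0$. Its chart is $[\CC^2/G_\sigma]$ at an R-cone and $[\{\alpha\beta=\zeta^r\}/\bmu_r]$ at a T-cone. The general fibre is deformation equivalent to $\cX$.
\end{proposition}

\begin{proof}
First, $X$ is a qG-deformation of $X_0$ (compare \cite{BC}). Indeed, after a finite base change, a degeneration of $X$ to $X_P$ has the form $\{\alpha\beta=\zeta^{l}\prod_i(\zeta^r+s_i)\}/\bmu_r$ at each singular point, with $0\le l<r$. Blow up the Weil divisors $(\alpha,\zeta^r+s_i)$ in succession. This is an isomorphism on the general fibre, where the factors are coprime. On the central fibre it splits off the T-cones one at a time.

Since $-K_{X_0}$ is big, there are no local-to-global obstructions to deforming $X_0$ \cite[Proposition~3.1]{HP}. Line bundles extend because $\rH^2(\cO_{X_0})=0$. Embed $X_0$ equivariantly in a projective space by a complete linear system. The qG-locus of the Hilbert scheme \cite{Kol} is then $T$-invariant and smooth at $[X_0]$. It maps smoothly to the product of the lines with coordinates $s$, one for each T-cone with $r\ge2$.

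Cutting by $T$-eigenfunctions, choose a smooth invariant affine subvariety $U$ through $0=[X_0]$ which is \'etale over this product at $0$. The weights of $T_0U$ are the forms $h$, which are non-zero. After shrinking $U$, the point $0$ is its only fixed point.

The total space over $U$ is locally $\CC^3/\bmu_r$ or $\CC^2/G_\sigma$ times a smooth factor. Let $\fX$ be the associated orbifold. Near $[X_0]$, the part of the qG-locus where all the $s$ are non-zero is connected and carries a smooth family of orbifolds. This gives the last assertion.
\end{proof}

Specialisation gives $\rH^\bullet(X_0;\QQ)\cong\rH^\bullet(X;\QQ)$, with $\sum D_i=c_1$. We fix one such identification.

We write $\lambda\in N_\CC$ for the equivariant parameter, so that weights are linear forms in $\lambda$. Recall that $\rH_T^\bullet(X_0)$ is the ring of continuous piecewise polynomials on the fan. Its quotient by the linear functions is $\rH^\bullet(X_0)$, and $D_i$ is the $i$th component of $\varphi(\lambda)$. The virtual bundle $\cT=T_\fX-T_U$ has the following weights at the fixed points:
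\[
\cT_\sigma=(u)+(u')\ \text{ for an R-cone},\qquad
\cT_\sigma=(ru)+(ru')+(h/r)-(h)\ \text{ for a T-cone}.
\]
In both cases the isotropy group $G_\sigma$ is the quotient of $N$ by the sublattice on which all the weights are integral. An element $k\in N$ acts on the summand of weight $A$ by $e^{2\pi\ri A(k)}$, and we write $\one_k$ for its sector. The twisted sectors of $\fX$ at a T-cone have age $1+\langle h(k)/r\rangle>1$.

\subsection{Localisation}
Fixed stable maps to $\fX$ lie in the toric boundary of the central fibre. We define the equivariant genus-zero invariants of $\fX$ by localisation, with degrees in $\rH_2(X_0)$. We multiply both the invariants and the pairing by the Euler class $\mathbf e(T_0U)$, which does not change the Givental cone.

\begin{lemma}\label{lem:special}
Let $\tau=\sum_{b\in\Jun}\tau_b\one_b$. Discard from $J_\fX(\tau,z)$ the twisted sectors at T-cones. The non-equivariant limit of the result is $J_\cX(\tau,z)$.
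\end{lemma}

\begin{proof}
This is the regular specialisation argument of \cite{Gue}. The moduli spaces $\mathcal M$ of genus-zero stable maps to $\fX$ are proper over $U$. On a class supported over $0$, the Gysin map $0^!$ is multiplication by $\mathbf e(T_0U)$. So the rescaled invariants are integrals over the equivariant class $0^![\mathcal M]^{\mathrm{vir}}$, which has proper support. With insertions from $\rH^\bullet_T(X_0)$ and from the sectors of R-cones, they are polynomials in $\lambda$. Their value at $\lambda=0$ is unchanged when $0$ is moved to a nearby general point of $U$, and there it is an invariant of $\cX$. On the same classes, the rescaled pairing is the equivariant Poincar\'e pairing, which is perfect over $\CC[\lambda]$ and reduces to that of $\cX$.
\end{proof}

An \emph{edge datum} consists of two cones $\sigma,\sigma'$ sharing a ray $\rho_i$, taken in either order, and an integer $d>0$. Let $\ell$ be as in \eqref{eq:wall}, and choose $k_0\in N$ with $\ell(k_0)=-d$. Let $f\colon C\to\fX$ be the representable cover of $D_i$ of degree $d$ which is totally ramified over the fixed points. For a localised class $\mathsf F$, let $\mathsf F_\sigma$ be its restriction to the fixed point $\sigma$, and let $\mathsf F_{\sigma,k}$ be the coefficient of $\one_k$ in it.

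\begin{proposition}\label{prop:criterion}
Let $\mathsf F\equiv z\pmod\fm$ be a series in the variables of $\Lambda$ whose coefficients are rational in $(\lambda,z)$. It lies on the Givental cone of $\fX$ if the following hold.
\begin{enumerate}
\item[(C1)] Apart from $z=0,\infty$, the poles in $z$ of $\mathsf F_\sigma$ are simple. They occur only in $\mathsf F_{\sigma,k_0}$ at $z=-\ell(\lambda)/d$, for some edge datum.
\item[(C2)] For every edge datum, with $\cT_\sigma^{k_0}$ the part of $\cT_\sigma$ fixed by $k_0$,
\[
\Res_{z=-\ell/d}\mathsf F_{\sigma,k_0}
=q^{d[D_i]}\,\frac{|G_\sigma|}{d}\,
\frac{\mathbf e(\cT_\sigma^{k_0})}{\mathbf e(\chi(C,f^*\cT)^{\mathrm{mov}})}\;
\mathsf F_{\sigma',k_0}\big|_{z=-\ell/d}.
\]
\item[(C3)] The expansion of $\mathsf F_\sigma$ at $z=0$ lies on the equivariant cone of $[\CC^2/G_\sigma]$ for an R-cone, and of $[\CC^3/\bmu_r]$ for a T-cone.
\end{enumerate}
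\end{proposition}

\begin{proof}
For toric stacks this is the characterisation in \cite[\S6]{CCIT1}. The proof that points of the cone satisfy (C1)--(C3) uses only the localisation formula as a sum over decorated trees \cite{Liu}. We check that this formula has the same form for $\fX$.

The fixed points are isolated and have abelian isotropy. The complete invariant curves are the $D_i$. Each is a smooth orbifold line with trivial generic isotropy, and the two through a fixed point have independent tangent weights. So the fixed loci, their automorphism groups and the node-smoothing factors are as in the toric case.

Next, $\rH^\bullet(C,f^*N_{D_i/\fX})$ has no fixed part. Indeed, the subtorus generated by $\rho_i$ fixes $D_i$ pointwise. As $h(\rho_i)\ne0$ for both adjacent cones, its fixed locus is smooth over its fixed locus in $U$ along $D_i$. So the part of the normal bundle on which it acts trivially is a constant subbundle of $T_0U$, whose $T$-weights are non-zero. Thus an edge contributes $\mathbf e(\chi(C,f^*\cT)^{\mathrm{mov}})^{-1}$.

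A vertex contributes the invariants of $\mathrm BG_\sigma$ twisted by $\mathbf e^{-1}$ and $\cT_\sigma$. Summands of $\cT_\sigma$ on which $G_\sigma$ acts trivially rescale these invariants and the pairing by the same factor, so they do not affect the cone.

Now, as in \cite{CCIT1}, the trees whose distinguished marked point lies on an edge give the poles in (C1) and the residues in (C2). The remaining trees give (C3).

Conversely, a series satisfying (C1)--(C3) is determined by its polynomial part at $z=\infty$. This follows by induction on the $\fm$-adic order: (C2) fixes the principal parts away from $z=0$, and then (C3) fixes the principal part at $z=0$. So $\mathsf F$ is the point of the cone with the same polynomial part.
\end{proof}

For $c\in\QQ$ define a rational function $[A]_c$ of $A$ and $z$ by
\[
[A]_c=1\quad(0\le c<1),\qquad[A]_{c+1}=(A-cz)[A]_c .
\]

\begin{lemma}\label{lem:local}
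Let $\ZZ^p\subset\widetilde N\subset\QQ^p$ be a lattice and $G=\widetilde N/\ZZ^p$. Give $\CC^p$ non-zero weights $A_1,\dots,A_p$. Let $k_1,\dots,k_l\in\widetilde N$, and put $k(\mathbf n)=\sum n_jk_j$. Then
\[
z\sum_{\mathbf n\in\NN^l}\frac{s^{\mathbf n}}{\mathbf n!\,z^{|\mathbf n|}}\prod_{i=1}^p[A_i]_{k(\mathbf n)_i}\,\one_{k(\mathbf n)},
\]
expanded at $z=0$, lies on the cone of $[\CC^p/G]$. This remains true if the $\mathbf n$th term is multiplied by $\prod_{c=1}^{\epsilon\cdot\mathbf n}(H+cz)$, for any $\epsilon\in\NN^l$ and any weight $H$.
\end{lemma}

\begin{proof}
Compactify $[\CC^p/G]$ by adding the ray $(-1,\dots,-1)$, and extend the stacky fan by the $k_j$. By the mirror theorem of \cite{CCIT1}, the restriction of the extended I-function to the origin lies on the cone of $[\CC^p/G]$. This restriction is a power series in two kinds of variables: the Novikov variable $Q$, and the extended variables multiplied by powers of $Q$, which we call $s_j$. The equations of the cone do not involve $Q$. So we may regard $Q$ and the $s_j$ as independent, and put $Q=0$. This gives the first claim.

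For the second, add a coordinate of weight $A$ on which $G$ acts trivially, give $k_j$ the last entry $\epsilon_j$, and replace $s_j$ by $(-1)^{\epsilon_j}s_j$. We obtain a family $\mathsf F(A)$ on the same cone, with coefficients polynomial in $A$. Let $\mathbf T$ be the tangent space at $\mathsf F(A)$. Then $z\mathbf T$ contains $\mathsf F(A)$, lies in the cone, and is preserved by $z\partial_A$, by the standard properties recalled in \cite[\S2]{CCIT1}. So $e^{-z\partial_A}\mathsf F(A)=\mathsf F(A-z)$ lies on the cone. Put $A=-H$ and use $(-1)^j[-H-z]_j=\prod_{c=1}^j(H+cz)$.
\end{proof}

\section{The J-function}\label{sec:J}

\subsection{Formal Mellin transforms}\label{sec:mellin}
Define a linear functional on Laurent polynomials by
\begin{equation}\label{eq:M}
\mathsf M_\sigma(x_\sigma^k)=\prod_{A\in\cT_\sigma}[A(\lambda)]_{A(k)}^{\pm1}\;\one_k ,
\end{equation}
where the exponent is the sign of $A$ in $\cT_\sigma$. This is a formal version of the integral $\int x_\sigma^{k-\lambda/z}e^{W_\sigma/z}\Omega$. For an R-cone it is the localisation map used for toric stacks in \cite{CCIT2}. For a T-cone and $j\ge0$ we have
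\begin{equation}\label{eq:beta}
\mathsf M_\sigma\big(x_\sigma^k(1+y_\sigma)^j\big)=
\frac{[ru]_{ru(k)-j}\,[ru']_{ru'(k)}\,[h/r]_{h(k)/r}}{[h]_{h(k)-j}}\;\one_k .
\end{equation}
This follows by induction on $j$, since $ru(\eta)=-1$, $ru'(\eta)=1$ and
\[
\big(ru-(ru(k)-j-1)z\big)+\big(ru'-ru'(k)z\big)=h-(h(k)-j-1)z.
\]
For every cone and every $m\in M_\QQ$ we can integrate by parts:
\begin{equation}\label{eq:parts}
\mathsf M_\sigma(z\partial_mg+g\,\partial_mW_\sigma)=m(\lambda)\,\mathsf M_\sigma(g).
\end{equation}
For an R-cone and $m=u,u'$ this is the recursion defining the bracket. For a T-cone take $m=h/r$ and $m=ru'$. Then $\partial_mW_\sigma$ is $W_\sigma$ and $rx_\sigma^{\rho+\eta}(1+y_\sigma)^{r-1}$ respectively, and \eqref{eq:parts} follows from \eqref{eq:beta}.

For $G=ge^{W/z}$ with $g\in\cO(\cB)[N][z]$ put
\[
\Pi_\sigma(G)=q^{\varphi_\sigma(\lambda)/z}\,\mathsf M_\sigma(Ge^{-W_\sigma/z}).
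\]
This converges $\fm$-adically by Lemma~\ref{lem:W}(a). We have
\begin{equation}\label{eq:Pi}
\Pi_\sigma(z\partial_mG)=m(\lambda)\Pi_\sigma(G),\qquad\Pi_\sigma(\xi G)=\xi\,\Pi_\sigma(G)
\end{equation}
for vector fields $\xi$ on $\cB$. The first identity is \eqref{eq:parts}. The second follows from the first, because $q_i\partial_{q_i}$ at fixed $x$ and at fixed $x_\sigma$ differ by $\partial_m$, where $m$ is the $i$th component of $\varphi_\sigma$.

Take an edge datum, allowing also $d=0$ with $k_0=0$. On the hyperplane $\ell(\lambda)+dz=0$ write $\lambda=zk_0+v\rho_i$, and put
\[
\mathsf R(G)=\sum_{j\in\ZZ}[v]_j\cdot\Big(\text{coefficient of }x^{k_0}(w^{\rho_i})^j\text{ in }Ge^{-w^{\rho_i}/z}\Big).
\]
In the monomials $x_\sigma^k$, each term of $W-w^{\rho_i}$ has coefficient in $\fm$ or has $\ell(k)>0$. So this sum converges, and so do the rearrangements below.

\begin{lemma}\label{lem:edge}
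On this hyperplane, for the components along $\one_{k_0}$,
\begin{align*}
\mathsf M_{\sigma'}(Ge^{-W_{\sigma'}/z})&=\mathsf M_{\sigma'}(x^{k_0})\,\mathsf R(G),\\
\Res\mathsf M_\sigma(Ge^{-W_\sigma/z})&=\Res\mathsf M_\sigma(x^{k_0})\cdot\mathsf R(G)\qquad(d>0).
\end{align*}
\end{lemma}

\begin{proof}
The only weight of $\cT_\sigma$ vanishing on $\rho_i$ is $\ell/|G_\sigma|$. By \eqref{eq:M}, the residue of $\mathsf M_\sigma(x^k)$ is therefore zero when $\ell(k)>-d$. All terms of $W_\sigma-w^{\rho_i}$ have $\ell>0$, so
\[
\Psi(g)=\Res\mathsf M_\sigma\big(ge^{(w^{\rho_i}-W_\sigma)/z}\big)
\]
is well defined. It satisfies \eqref{eq:parts} with $w^{\rho_i}$ in place of $W_\sigma$. Taking $m=\ell$ shows that $\Psi(x^k)=0$ unless $\ell(k)=-d$. Taking $m(\rho_i)=1$ gives $\Psi(x^{k_0}(w^{\rho_i})^j)=[v]_j\Psi(x^{k_0})$. This proves the second formula. The first is proved in the same way, because the component of $\mathsf M_{\sigma'}(x^k)$ along $\one_{k_0}$ is regular on the hyperplane and vanishes there when $\ell(k)<-d$.
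\end{proof}

Expand at $z=\infty$. The coefficients of $\mathsf M_\sigma(x_\sigma^k)$ are then polynomial in $\lambda$ for an R-cone. The same holds in the untwisted sector of a T-cone, where a factor $h$ in the denominator cancels against $h/r$. By Lemma~\ref{lem:edge} with $d=0$, the untwisted components of the $\Pi_\sigma(G)$ agree along the rays. So they define a class in $\rH^\bullet_T(X_0)$.

Let $\Pi(G)$ be the $\bH$-valued series consisting of the non-equivariant limit of this class and of the twisted components at R-cones, evaluated at $\lambda=0$. Since $[0]_j=0$ for $j>0$ and $[0]_{-j}=1/(j!z^j)$ for $j\geq0$, putting $v=0$ in Lemma~\ref{lem:edge} shows that
\begin{equation}\label{eq:CT}
\text{the component of $\Pi(G)$ along $\one$ is the constant term of $G$.}
\end{equation}
Our I-function is
\begin{equation}\label{eq:I}
I=z\,\Pi(e^{W/z}).
\end{equation}

\subsection{A point of the Givental cone}

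\begin{proposition}\label{prop:cone}
The series $\mathsf F_\sigma=z\,\mathsf M_\sigma(e^{(W-W_\sigma)/z})$ define a point of the Givental cone of $\fX$.
\end{proposition}

\begin{proof}
\emph{Conditions (C1) and (C3).} For an R-cone they follow from \eqref{eq:M} and Lemma~\ref{lem:local}. Let $\sigma$ be a T-cone. By mutability and Lemma~\ref{lem:W}(a),
\[
W-W_\sigma=\sum_js_j\,x_\sigma^{k_j}(1+y_\sigma)^{h(k_j)+\epsilon_j},
\qquad\epsilon_j=\max(0,-h(k_j)),\quad s_j\in\fm .
\]
A term of the exponential is a multiple of $x_\sigma^k(1+y_\sigma)^{h(k)+\epsilon}$, where $k=\sum n_jk_j$ and $\epsilon=\sum n_j\epsilon_j\ge\max(0,-h(k))$. By \eqref{eq:beta} its transform is
\begin{equation}\label{eq:term}
[ru]_{-ru'(k)-\epsilon}\,[ru']_{ru'(k)}\,[h/r]_{h(k)/r}\prod_{c=1}^{\epsilon}(h+cz)\;\one_k .
\end{equation}
The three indices are additive in $\mathbf n$, so Lemma~\ref{lem:local} gives (C3). The poles of $[h/r]_{h(k)/r}$ lie at $h+cz=0$ for integers $0<c\le-h(k)$, and the last product cancels them. The poles of the first two brackets are those allowed by (C1).

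\emph{Condition (C2).} By Lemma~\ref{lem:edge} and \eqref{eq:wall}, it suffices to prove
\begin{equation}\label{eq:ratio}
\frac{\Res\mathsf M_\sigma(x_\sigma^{k_0})}{\mathsf M_{\sigma'}(x_{\sigma'}^{k_0})}
=\frac{|G_\sigma|}d\,\frac{\mathbf e(\cT_\sigma^{k_0})}{\mathbf e(\chi(C,f^*\cT)^{\mathrm{mov}})}.
\end{equation}
The map $f$ is an orbit of the cocharacter $-k_0$. On the hyperplane, the tangent weight of the coarse curve over $\sigma$ is $-z$. So the local sections there of a summand of weight $A$ have the weights $A+sz$, with $s\ge0$ and $s+A(k_0)\in\ZZ$. Over $\sigma'$ the same holds with $s\le0$. Define the rational character
\[
\theta_\sigma=\sum_{A\in\cT_\sigma}\pm\sum_{s>0,\ s+A(k_0)\in\ZZ}e^{A+sz}.
\]
Localisation on $C$ gives $\chi(C,f^*\cT)=\cT_\sigma^{k_0}+\theta_\sigma-\theta_{\sigma'}$.

Let $\theta$ be the sum defining $\theta_\sigma$, with $s>0$ replaced by $s>-A(k_0)$. Then
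\[
\theta=\frac{e^z}{1-e^z}\sum_{A\in\cT_\sigma}\pm e^{vA(\rho_i)}=\frac{e^z(1+e^v)}{1-e^z}
\]
for both types of cone. So $\sigma'$ gives the same $\theta$. By the definition of the bracket, $\theta-\theta_\sigma$ is a finite sum whose weights are the factors of $\mathsf M_\sigma(x_\sigma^{k_0})$, and likewise for $\sigma'$. Exactly one of all these factors has weight zero, namely $|G_\sigma|/(\ell+dz)$, and its residue is $|G_\sigma|/d$. Since $\cT_\sigma^{k_0}-\chi(C,f^*\cT)=(\theta-\theta_\sigma)-(\theta-\theta_{\sigma'})$, we obtain \eqref{eq:ratio}.
\end{proof}

\subsection{The mirror map}
Let $W^{(s)}$ be obtained from $W$ by the substitution $x^k\mapsto x^kF_\sigma^{-sh(k)}$, with $F_\sigma$ as in \eqref{eq:edge}. Put $G_s=F_\sigma^{sh(\lambda)/z}e^{W^{(s)}/z}$. As $\partial_hF_\sigma=0$, we have $z\,\partial_sG_s=(h(\lambda)-z\partial_h)(G_s\log F_\sigma)$. By \eqref{eq:parts} the transform of $G_s$ is independent of $s$, so
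\begin{equation}\label{eq:mutate}
\mathsf F_\sigma=z\,\mathsf M_\sigma\big(F_\sigma^{h(\lambda)/z}e^{(W^{(1)}-W_\sigma)/z}\big).
\end{equation}
The part of $W^{(1)}$ of height $r$ is $W_\sigma$. The coefficient of any other $x_\sigma^k$ in $W^{(1)}$ has degree $1-h(k)/r>0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
The transform $\mathsf M_\sigma(x_\sigma^k)$ has degree $h(k)/r$, so $\mathsf F_\sigma$ is homogeneous of degree $1$. By \eqref{eq:term} its expansion at $z=\infty$ is polynomial in $\lambda$ in every sector.

By \eqref{eq:mutate}, the part of $\mathsf F_\sigma$ of degree $0$ in $(q,a)$ is $z\mathsf M_\sigma(F_\sigma^{h(\lambda)/z})$. This is $z+O(z^{-1})$, because $\log F_\sigma$ has no constant term and $\mathsf M_\sigma(y_\sigma^j)=O(z^{-1})$ for $j\ne0$.

In the part of positive degree in $(q,a)$, the only non-negative power of $z$ that can occur is $z^0$. It multiplies classes of degree less than $1$, that is, $\one$ and the $\one_b$ with $b\in\Jun$. By \eqref{eq:CT} the coefficient of $\one$ is the constant term of $W$, which is zero. Hence $\mathsf F=z+\tau+O(z^{-1})$ with $\tau=\sum_{b\in\Jun}\tau_b\one_b$. Proposition~\ref{prop:cone} gives $\mathsf F=J_\fX(\tau,z)$. Lemma~\ref{lem:special} and the divisor equation give $I=J_\cX(\mathbf t,z)$.

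It remains to study $\tau$. Let $b$ lie in the R-cone $\sigma$. By \eqref{eq:mutate},
\begin{equation}\label{eq:tau}
\tau_b=\text{coefficient of }z^{-1}\one_b\text{ in }\mathsf M_\sigma\big(e^{(W^{(1)}-W_\sigma)/z}\big)\big|_{\lambda=0}.
\end{equation}
Here $F_\sigma$ is $F_E$ times a monomial, so by mutability $W^{(1)}$ is a Laurent polynomial over $\cO(\cB)$. Only finitely many terms of the exponential have degree $1-\nu(b)$. Thus $\tau_b\in\cO(\cB)$.

Write $\tau_b$ as a linear form in the $a_{b'}$ with $\nu(b')=\nu(b)$, plus a polynomial in $q$ and in the $a_{b'}$ of smaller degree. The coefficient of $a_{b'}$ in the linear form comes from the part of $\partial W^{(1)}/\partial a_{b'}$ of height $j=h(b)$. By Lemma~\ref{lem:W}(b) this part is zero unless $b'\in\sigma$. If $b'\in\sigma$, it is the quotient by $F_\sigma^j$ of a polynomial supported on $b'$ and on the T-cones over $E$. Since $F_\sigma$ is a polynomial in $y_\sigma^{-1}$ with constant term $1$, the quotient is $x_\sigma^{b'}$ plus a combination of the earlier points of $\Jun\cap\sigma$ at this height. So the linear forms are unitriangular. Induction on the degree shows that $(q,a)\mapsto(q,\tau)$ is an automorphism.
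\end{proof}

\subsection{An example: $X_{1,1/3}$}\label{sec:example}
For the surface $X_{10}\subset\mathbb P(1,2,3,5)$ and $q=1$, one member of the family is
\[
W=x^{-3}y^{-5}(1+x+y)^{10}-2520.
\]
The R-cone is spanned by $(-3,-4)$ and $(-3,-5)$. We have $\Jun=\{(-2,-3)\}$, and $a=360$ for this member. Here $F_\sigma=(1+y)^3$, so the part of $W^{(1)}$ of height $2$ is $10x^{-2}y^{-5}(1+y)^3$. At $\lambda=0$ the functional $\mathsf M_\sigma$ takes the values $\frac25,-\frac12,1,-\frac12$ on its four monomials. Formula \eqref{eq:tau} gives $\tau=4-15+30-5=14$, and hence $\tau=a-346$ in general. The value $14$ is the twisted coefficient of the I-function in \cite[\S7]{OP}, and $a-346$ is the mirror map found in \cite{GS1}.

\section{The quantum connection}\label{sec:D}

Let $\tau$ be the mirror map just constructed. Let $\cD$ be the ring of operators generated by $\cO(\cB)[z]$ and the $z\xi$.

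\begin{lemma}\label{lem:cyclic}
Every twisted sector $b$ of an R-cone $\sigma$ is a sum of elements of $\Jun\cap\sigma$. The $\cD$-module $\cQ_\tau$ is generated by $\one$.
\end{lemma}

\begin{proof}
Since $r\ge2$, Pick's formula shows that the triangle $0\rho\rho'$ has an interior lattice point. So the compact part of the boundary of the convex hull of $\sigma\cap N\smallsetminus0$ meets the segment $\rho\rho'$ only at its ends. The lattice points on this boundary generate the monoid $\sigma\cap N$. Those other than $\rho,\rho'$ lie in $\Jun$, and $\rho,\rho'$ cannot occur in a decomposition of $b$. This proves the first claim.

It follows that $\bH$ has a basis of Chen--Ruan monomials in the $D_i$ and the $\one_b$ with $b\in\Jun$. Use $(q,\tau)$ as coordinates on $\cB$. Apply to $\one$ the corresponding monomials in $z\nabla_{q_i\partial_{q_i}}$ and $z\nabla_{\partial_{\tau_b}}$. The corrections to the classical products have coefficients of positive degree, so they lie in cohomology of lower degree. We therefore get a basis of $\cQ_\tau$.
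\end{proof}

\begin{lemma}\label{lem:scalar}
A $\cD$-linear endomorphism $\psi$ of $\cQ_\tau$ of degree $0$ is a constant.
\end{lemma}

\begin{proof}
The matrix $\Psi=S\psi S^{-1}$ is a Laurent series in $z^{-1}$ over $\cO(\cB)$. It satisfies $\partial_{a_b}\Psi=0$ and $zq_i\partial_{q_i}\Psi=-[D_i,\Psi]$. The commutator with $D_i$ is nilpotent, so $\Psi$ is constant on $\cB$. Hence $\psi(\one)=S^{-1}\Psi S(\one)$ is $\Psi(\one)$ plus terms whose coefficients in $\cO(\cB)$ have positive degree. But $\psi(\one)$ is polynomial in $z$ and has degree $0$. So it is a constant multiple of $\one$, and we conclude by Lemma~\ref{lem:cyclic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Suppose that $L\in\cD$ annihilates $[\Omega]\in\cG$. Restricting to the affine open set $T^\vee\times\cB$, we find $Le^{W/z}=\sum_jz\partial_{m_j}(g_je^{W/z})$ with $g_j\in\cO(\cB)[N][z]$. By \eqref{eq:Pi} this gives $LI=0$, and by part (i) we get $L\one=0$ in $\cQ_\tau$.

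By Lemma~\ref{lem:cyclic} there is thus a surjection $\cD[\Omega]\to\cQ_\tau$ sending $[\Omega]$ to $\one$. By Proposition~\ref{prop:G} its source is torsion-free of rank at most $\mu$, so it is an isomorphism. Its inverse is a graded $\cD$-linear injection $\iota\colon\cQ_\tau\to\cG$ between locally free modules of rank $\mu$.

Pull back the pairing of $\cG$ by $\iota$. The result is flat, non-zero and of degree $-2$. It differs from the Poincar\'e pairing by an endomorphism as in Lemma~\ref{lem:scalar}, hence by a non-zero constant. Taking determinants, we see that $\det\iota$ is a unit. So $\iota$ is an isomorphism.
\end{proof}

\section{The integral structure}\label{sec:gamma}

The description of $W$ along $B$ in \S\ref{sec:brieskorn} is uniform in the parameters, so the rapid decay homology of $(Y,W)$ is a local system on $\cB$. After tensoring with $\CC$, integration identifies it with the dual of $\cG|_{z=-1}$ \cite{Hie}. By Theorem~\ref{thm:main}(ii) and Lemma~\ref{lem:cyclic}, each integral $\int_\gamma e^{-W}\Omega$ is therefore equal to $\int_{\mathrm I\cX}\bS(\one)|_{z=-1}\cup\kappa$ for a unique $\kappa\in\bH$. The integrals over integer cycles form a lattice $\mathbb L$ of rank $\mu$, which is stable under monodromy. We show that $\mathbb L$ contains the central charges of a set of generators of $K(\cX)$.

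\subsection{Points}\label{sec:points}
By \eqref{eq:CT}, the central charge of a smooth point is the integral over the compact torus.

Let $p$ be the orbifold point of an R-cone $\sigma$, and let $\varrho$ be a character of $G_\sigma$. The Koszul resolution computes $\widetilde{\mathrm{ch}}(\cO_p\otimes\varrho)$. At $z=-1$ we have $\Gamma(\langle c\rangle)[0]_c=\Gamma(c)$ for $c\notin\ZZ$. So by \eqref{eq:charge} and \eqref{eq:I}, the charge $Z_{\cO_p\otimes\varrho}$ is obtained from $e^{W_\sigma-W}$ by the substitution
\begin{equation}\label{eq:hankel}
x_\sigma^k\longmapsto\frac{\varrho(k)}{|G_\sigma|}\prod_{c=u(k),\,u'(k)}\Gamma(c)\big(1-e^{-2\pi\ri c}\big),
\end{equation}
where we take limits at integer values of $c$.

The functions $X_1=w^\rho$ and $X_2=w^{\rho'}$ present $T^\vee$ as a covering of $(\CC^*)^2$ of degree $|G_\sigma|$. By Hankel's formula, \eqref{eq:hankel} is the integral of $x_\sigma^ke^{-X_1-X_2}\Omega$ over a lift of the product of two Hankel contours. The lifts correspond to the characters $\varrho$. We deform this product to the surface
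\[
X_1=-1+2|\theta_1|-|\theta_2|+\ri\theta_1,\qquad X_2=-1+2|\theta_2|-|\theta_1|+\ri\theta_2,\qquad\theta\in\RR^2,
\]
by switching on the cross terms linearly. During the deformation neither $X_j$ meets $\RR_{\ge0}$.

Put $\|\theta\|=1+|\theta_1|+|\theta_2|$. On the new surface $\operatorname{Re}(X_1+X_2)=\|\theta\|-3$, and both $|X_j|$ are comparable with $\|\theta\|$. Since $u+u'\le1$ on $P$, every monomial $x_\sigma^k$ of $W$ is $O(\|\theta\|)$. So when the coefficients of $W-W_\sigma$ are small, the surface is a rapid decay cycle for $W$, and $e^{W_\sigma-W}$ may be integrated term by term. Hence $Z_{\cO_p\otimes\varrho}\in\mathbb L$.

\subsection{The structure sheaf}
The next proof adapts the tropical method of \cite{AGIS}; compare \cite{FWZ}.

\begin{proposition}\label{prop:O}
For positive real $q$ one has $\int_{\RR_{>0}^2}e^{-W}\Omega=Z_{\cO_\cX}$.
\end{proposition}

\begin{proof}
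The boundary coefficients of $W$ are positive, so $\RR^2_{>0}$ is a rapid decay cycle. Let $\kappa\in\bH$ be its class. We must show that $\kappa=\mathrm{inv}^\star\widehat\Gamma$. Choose $\omega_i>0$ with $\omega=\sum\omega_iD_i$ ample. Put $q_i=e^{-L\omega_i}$ and $a=0$, and let $L\to\infty$. By \eqref{eq:I} the integral is $\int_X\kappa\,e^{L\omega}+o(1)$.

Put $s_i=\log w^{\rho_i}$ and $s=\max s_i$. In the coordinates $\log x$, the set $\{s\le0\}$ is the moment polygon of $L\omega$. We have $w^k\le e^{\nu(k)s}$, and the interior coefficients of $W$ tend to $0$. So $W\ge e^s/2$ for $s\ge0$ and $L$ large, and the region $s>\sqrt L$ contributes $o(1)$.

Cut the remaining region, of area $O(L^2)$, along the rays through the midpoints of the edges of the polygon. On the piece containing the vertex $\sigma$ we have $s_i\le-\delta L$ for all $\rho_i\notin\sigma$, with $\delta>0$ fixed. There each $w^k$ with $k\notin\sigma$ is exponentially small in $L$, and so is $W-W_\sigma$. The same reasoning applies to $W^0=\sum w^{\rho_i}$. Therefore
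\begin{equation}\label{eq:corners}
\int e^{-W}\Omega=\int e^{-W^0}\Omega+\sum_{\text{T-cones}}\int\big(e^{-W_\sigma}-e^{-w^\rho-w^{\rho'}}\big)\Omega+o(1).
\end{equation}

Since $e^{-e^{s}}=\int_s^\infty e^{\theta-e^\theta}d\theta$, the first term on the right is the mean area of the polygon $\{s_i\le\theta_i\}$, for independent $\theta_i$ of density $e^{\theta-e^\theta}$. Outside a set contributing $o(1)$, this area is $\frac12(L\omega+\sum\theta_iD_i)^2$. So the term equals $\int_{X_0}e^{L\omega}\prod\Gamma(1+D_i)+o(1)$.

For a T-cone, insert $(w^\rho w^{\rho'})^c$ in the integrand, with $c>0$. Euler's Beta integral gives
\[
\frac1{r^2c^2}\left(\frac{\Gamma(1+2c)\Gamma(1+rc)^2}{\Gamma(1+2rc)}-\Gamma(1+c)^2\right),
\]
which tends to $\zeta(2)(r^{-2}-1)$ as $c\to0$. A T-cone contributes $r^{-2}$ to the orbifold Euler number $\int c_2$ of the toric orbifold over $X_0$, and it contributes $1$ to that of $\cX$. So \eqref{eq:corners} equals $\int_X\widehat\Gamma\,e^{L\omega}+o(1)$. Varying $\omega$ determines the untwisted part of $\kappa$.

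Finally let $b$ be a twisted sector of $\sigma$. Write $b=\sum b_j$ as in Lemma~\ref{lem:cyclic}, and apply $\prod(-\partial_{a_{b_j}})$ before putting $a=0$. By Lemma~\ref{lem:W}(a) this multiplies $e^{-W}$ by a polynomial congruent to $w^b$ modulo $\fm$. By \eqref{eq:Pi} the result tends to $\kappa_b/|G_\sigma|$. By the estimates above it also tends to
\[
\int w^be^{-W_\sigma}\Omega=\Gamma(u(b))\Gamma(u'(b))/|G_\sigma|.\qedhere
\]
\end{proof}

\subsection{Line bundles}
Let $V$ be a line bundle on $\cX$. Remove from $X$ the Milnor fibres and small neighbourhoods of the singular points. The result is diffeomorphic to the complement in $X_0$ of neighbourhoods of the fixed points, whose second integral cohomology is $\mathrm{Cl}(X_0)$. So $c_1(V)$ restricts to a class $\sum l_iD_i$ with $l\in\ZZ^n$. At an R-cone, $k\in G_\sigma$ acts on $V$ by $e^{2\pi\ri\,l\cdot\varphi_\sigma(k)}$.

At a T-cone $\langle\rho_i,\rho_{i+1}\rangle$ the link has $\rH^2=\ZZ/r^2$, and the class extends over the Milnor fibre, which has $\rH^2=\ZZ/r$. So it lies in the subgroup of order $r$. This means that $l_i\equiv l_{i+1}\pmod r$.

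Now follow the path
\[
q_i\mapsto e^{-2\pi\ri\,s\,l_i}q_i,\qquad a_b\mapsto e^{2\pi\ri\,s\,l\cdot\varphi(b)}a_b,\qquad0\le s\le1 .
\]
At its end the $w^{\rho_i}$, the $a_bw^b$, and the $y_\sigma$ of all T-cones have returned to their initial values. By uniqueness in Lemma~\ref{lem:W}, so has the pair $(Y,W)$. On the other hand, $q^{D/z}$ at $z=-1$ has been multiplied by $e^{2\pi\ri\,c_1(V)}$. The coefficient of $x_\sigma^k$ in $e^{W_\sigma-W}$ has been multiplied by $e^{2\pi\ri\,l\cdot\varphi_\sigma(k)}$, which is $1$ in the untwisted sector. So continuation along the path turns $Z_{\cO_\cX}$ into $Z_V$. By Proposition~\ref{prop:O}, $Z_V\in\mathbb L$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
The stacky points of $\cX$ are isolated, so $K(\cX)$ is generated by line bundles and by sheaves supported at points. Hence $\mathbb L$ contains every $Z_V$.

The derived category of $\cX$ is generated semiorthogonally by that of the minimal resolution of $X$ and an exceptional collection \cite{IU}. The resolution is rational, so $\cX$ has a full exceptional collection. Thus the Euler form on $K(\cX)$ is unimodular, and the $Z_V$ form a sublattice of rank $\mu$ in $\mathbb L$.

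Transport one of two cycles along a half turn in $z$ and intersect it with the other. This gives an integer-valued form on $\mathbb L$. It is a constant multiple of the form induced by the pairing of $\cG$ \cite{FSY}. By part (ii) and \S\ref{sec:QDM}, it restricts on $K(\cX)$ to a constant multiple of the Euler form. The cycle $\RR^2_{>0}$ meets the compact torus transversally in one point, so the constant is $\pm1$. A unimodular lattice has no proper overlattice of finite index on which the form is integral. Hence $\mathbb L=\{Z_V\}$.
\end{proof}

\section{Consequences}\label{sec:consequences}

\subsection{Quantum periods}

\begin{corollary}\label{cor:B}
In the situation $(\star)$, the restriction of $\tau$ to $q=1$ is a polynomial isomorphism $\Phi\colon\mathbf L^{\mathrm T}(P)\to\bigoplus_{b\in\Jun}\CC\one_b$ with $\widehat G_X(\Phi(f);t)=\pi_f(t)$. If $X$ has only $\frac13(1,1)$ points, then $\Phi$ is a translation in the coordinates $a_b$. So Conjecture~\ref{conj:B} holds for all 26 such families, including $X_{5,5/3}$.
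\end{corollary}

\begin{proof}
At $q=1$ the $W_E$ are the T-binomial edge polynomials, and our mutability condition characterises the maximally mutable Laurent polynomials \cite[Propositions~3.7 and~3.9]{CKPT}. By Lemma~\ref{lem:W}, the map $a\mapsto W|_{q=1}$ is an affine-linear isomorphism onto $\mathbf L^{\mathrm T}(P)$. By homogeneity, the quantum period is the component of $J_\cX/z$ along $\one$ at $q=1$ and $z=1/t$. By \eqref{eq:CT} it is the constant term of $e^{tf}$, whose regularisation is $\pi_f$. Each $\frac13(1,1)$ point contributes one element of $\Jun$, and all the $a_b$ then have degree $\frac13$. The triangular form of $\tau$ gives $\tau_b=a_b+\text{constant}$.
\end{proof}

\subsection{Quantum cohomology}
The next result concerns only the deformation along $\cB$. Generic semisimplicity of the big quantum cohomology is proved in \cite{GS2} for blow-ups of toric surfaces at smooth points.

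\begin{corollary}
At each point of $\cB$ where $W$ has isolated critical points on $Y$, the algebra $(\bH,\star_{\mathbf t})$ is the Jacobian ring of $W$ on $Y$. If $X$ is singular, then this holds at a general point of $\cB$, and the algebra is semisimple there.
\end{corollary}

\begin{proof}
At such a point the fibre of $\cG$ at $z=0$ is the Jacobian ring times $\Omega$. The operator $z\nabla_\xi$ acts on it as multiplication by the derivative of $W$ along a local lift of $\xi$. On $\bH$ it acts by quantum multiplication. By Lemma~\ref{lem:cyclic} these operators generate both algebras, which proves the first claim.

By \eqref{eq:tame}, a non-isolated critical point lies on a complete curve in $Y$. For very general $q$ the points that we blew up are distinct, so this curve meets $T^\vee$. The edge polynomials of its equation are monomials times products $\prod(1+y_\sigma)^{n_\sigma}$ over T-cones, with the $n_\sigma$ not all zero. Going around its Newton polygon gives $\prod y_\sigma^{n_\sigma}=1$. Put $n_\sigma=0$ for R-cones. Since $y_\sigma^r=w^{\rho'}/w^\rho$ for a T-cone and $q$ is very general, the ratio $n_\sigma/r$ is the same for adjacent cones. This is impossible if there is an R-cone.

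Finally, the derivatives of $W$ along $\cB$ generate the Jacobian ring. So their differentials span the cokernel of the Hessian at each isolated critical point. This says that the total space of the critical locus over $\cB$ is smooth there. By generic smoothness, its general fibre is reduced.
\end{proof}

\end{document}
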